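\documentclass[a4paper,12pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\cW}{\mathcal W}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\pr}{pr}
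\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Trop}{Trop}

\begin{document}

\title{Very affine varieties determined by their wrapped Fukaya categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every variety over $\Qbar$ of dimension at least two has a dense open subset which is determined, as a complex algebraic variety, by its wrapped Fukaya category. The comparison is among all smooth very affine varieties with a volume form, and the category carries its natural grading by first homology. If the variety has positive geometric genus, the $\bZ$-graded category alone suffices. It follows that the absolute Galois group acts faithfully on Fukaya categories, and that the homology-graded category of a hyperplane complement is not determined by its matroid. The main step is to recover the fundamental group, modulo its largest rationally perfect subgroup, from the category.
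\end{abstract}

\maketitle

\section{Introduction}

Homological mirror symmetry (HMS) predicts that Fukaya categories can be computed by algebraic geometry on a mirror. For closed subvarieties of algebraic tori, the \emph{very affine} varieties, a precise proposal was made in \cite{AAK}. It has been confirmed for pairs of pants \cite{Nad}, for hypersurfaces \cite{GS} and for complete intersections \cite{MSZ}; see also \cite{Koz}. In all these results the mirror is built from Newton polytopes, and the category forgets the coefficients of the equations.

This article concerns the inverse problem: how much of a very affine variety does its Fukaya category remember? We show that beyond generic complete intersections it can remember everything, including the coefficients.

\subsection{Fukaya categories and tropical data}
Following a proposal of Seidel \cite{Sei2}, Morimura, Sibilla and Zhou \cite{MSZ} describe the Fukaya category of a complete intersection as the global sections of a sheaf on its tropical variety. The sheaf is read off from the combinatorics, and they suggest that the method should reach more general varieties. The natural next case is that of smooth tropical varieties, whose local models are complements of hyperplane arrangements. For simple real arrangements there is indeed a combinatorial description \cite{LLLM}. One may therefore ask whether the Fukaya category of a very affine variety is always determined by tropical data. More modestly, one may ask whether it is an algebraic invariant, that is, unchanged by Galois conjugation.

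A different expectation comes from the B-side, where Bondal and Orlov \cite{BO} recover a smooth projective variety with ample canonical bundle from its derived category. On the A-side, reconstruction results have mostly concerned Riemann surfaces \cite{LP,AS}. There one recovers topology only, since the Fukaya category does not change when the complex structure is deformed. We will see that in higher dimension the algebraic variety itself can be recovered.

\subsection{Main results. Varieties}
We fix $\Qbar\subset\bC$. Varieties are irreducible. A \emph{volume form} on a smooth affine variety $X$ is a nowhere vanishing algebraic form $\Omega$ of top degree. It has \emph{finite volume} if it extends holomorphically to a smooth compactification. Given $\Omega$, we write $\cW(X)$ for the split-closed, $\bZ$-graded, $\bC$-linear wrapped Fukaya category. Equivalences are always $\bC$-linear $A_\infty$ equivalences.

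The category has a second natural grading, by $H_X=H_1(X;\bZ)/\mathrm{torsion}$, which records the homology classes of chords. An equivalence $\cW(X)\simeq\cW(Y)$ is \emph{graded} if it respects these gradings for some isomorphism $H_X\cong H_Y$; see Definition \ref{df:graded}.

\begin{mainthm}\label{th:A}
Let $X$ be a variety over $\Qbar$ of dimension at least two. There is a dense, smooth, very affine open subset $U\subset X$, admitting a volume form, with the following properties. Let $Y$ be any smooth very affine complex variety with a volume form.
\begin{enumerate}
\item If there is a graded equivalence $\cW(U)\simeq\cW(Y)$, for some volume form on $U$, then $Y\cong U$ as complex algebraic varieties.
\item Suppose that a smooth projective model of $X$ has a nonzero holomorphic form $\Omega$ of top degree. Then $U$ can be chosen so that $\Omega$ is a volume form on it, and with this form any equivalence $\cW(U)\simeq\cW(Y)$ implies $Y\cong U$.
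\end{enumerate}
\end{mainthm}

There is no ambiguity by complex conjugation in the conclusion. The theorem applies to every open subset of $X$, so $U$ can be taken arbitrarily small. It answers both questions above in the negative.

\begin{maincor}\label{cr:B}
\begin{enumerate}
\item For every $\sigma\neq1$ in $\operatorname{Gal}(\Qbar/\bQ)$ there is a smooth very affine surface $U$ over $\Qbar$, with a volume form, such that $\cW(U)\not\simeq\cW(U^\sigma)$. The surfaces $U$ and $U^\sigma$ have the same weighted tropical variety.
\item There are two complex line arrangements with the same matroid whose complements admit no graded equivalence of wrapped Fukaya categories, for any choice of volume forms.
\end{enumerate}
\end{maincor}

\subsection{Main results. Fundamental groups}
The symplectic part of the proof applies to all very affine varieties, with no genericity assumption. For a group $G$, let $\rad G$ be the largest subgroup $N$ with $\Hom(N,\bQ)=0$. It exists because such subgroups generate another one. It is normal, and $G/\rad G$ has trivial radical. The radical is trivial for torsion-free abelian groups and for free groups, and triviality passes to subgroups and extensions.

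\begin{mainthm}\label{th:C}
Let $X$ and $Y$ be smooth affine varieties with volume forms, and let $\cW(X)\simeq\cW(Y)$ be an equivalence. Assume one of the following.
\begin{enumerate}
\item Both varieties are very affine and the equivalence is graded.
\item $X$ has finite volume, and $Y$ either has finite volume or is very affine.
\end{enumerate}
Then $\pi_1(X)/\rad\pi_1(X)\cong\pi_1(Y)/\rad\pi_1(Y)$.
\end{mainthm}

Let us outline the arguments. An equivalence is given by a bimodule, which we pull back to a covering of $X$. The dynamics at infinity show that its $\Ext^1$ becomes the first cohomology of that covering, so that it becomes rigid. A rigid object lifts to a covering of $Y$, essentially uniquely. The stabilizer of the lift is the graph of the isomorphism in Theorem \ref{th:C}. This occupies Sections 2--4 and the Appendix.

For Theorem \ref{th:A} we encode the equations of $U$ by a configuration of functions. The cohomology ring transports the configuration to $Y$, up to a scalar and a change of the constants (Section 5). The scalar is positive, because otherwise $\cW(U)$ would be proper. The fundamental group and a Belyi map then fix the constants (Section 6). Corollary \ref{cr:B} is proved in Section 7.

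Several ingredients are adapted from earlier work. The Floer theory rests on \cite{Ga1,Ga2,McL,GP}. Section 3 uses Gabriel's covering theory \cite{Gab} and extends to nonabelian groups the principle that rigid objects are equivariant; compare \cite{Sei3}. Recovering functions from Steinberg relations is an idea of birational anabelian geometry \cite{BT,Top}, and encoding equations by configurations goes back to von Staudt and Mn\"ev \cite{Mne}. Belyi maps were used to detect the Galois group in fundamental groups of surfaces in \cite{BCG,GJ}. Arrangements with the same matroid and different groups were found in \cite{Ryb,ACGM}. The form of Theorem \ref{th:A} is modelled on the anabelian neighbourhoods of \cite{SS}.

We do not know whether the homology grading can be omitted when the geometric genus is zero. Nor do we claim that a given equivalence is induced by an isomorphism.

\section{Wrapped Fukaya categories of affine varieties}
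In this section, we collect the Floer theory which we need. Throughout, $X$ is a smooth affine variety with a volume form. It has a Weinstein structure of finite type, canonical up to deformation \cite{Sei1}.

\subsection{Gradings}
The cocores $L_1,\dots,L_m$ generate $\cW(X)$, and their open--closed map hits the unit of $SH^*(X)$ \cite{CDGG,GPS}. Join each $L_i$ to a base point by a path. Since the $L_i$ are simply connected, every chord between them has a class in $G=\pi_1(X)$, and the $A_\infty$ operations multiply these classes. Passing to a strict model of $\bigoplus_{i,j}CW^*(L_i,L_j)$, we obtain a dg algebra
\[
A=\bigoplus_{g\in G}A_g,\qquad A_gA_h\subset A_{gh},\qquad \cW(X)\simeq\operatorname{Perf}A .
\]
The induced grading by a quotient $\Lambda$ of $H_X$ is called the \emph{weight}. For a second variety $Y$, the corresponding algebra is denoted by $B$.

\begin{definition}\label{df:graded}
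Let $\Lambda$ be a torsion-free quotient of both $H_X$ and $H_Y$. A \emph{$\Lambda$-graded equivalence} is an invertible $\Lambda$-graded $A$--$B$ bimodule $P$. It is a \emph{graded equivalence} if both quotient maps are isomorphisms.
\end{definition}

By Morita theory, an arbitrary equivalence is the case $\Lambda=0$. An invertible bimodule is perfect on each side.

\subsection{Twisted Hochschild cohomology}
Let $V$ be a representation of $G$, of any dimension. It defines a local system on $X$. It also defines a bimodule $A\otimes V$, with $a(b\otimes v)c=abc\otimes gv$ for $a\in A_g$. Symplectic cohomology with coefficients in $V$ is a direct sum over the weights of the orbits.

\begin{proposition}\label{pr:CO}
There is an isomorphism $SH^*(X;V)\cong HH^*(A,A\otimes V)$ which preserves weights. It is natural in $V$ and compatible with long exact sequences. For $V=\bC$ it is a ring isomorphism.
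\end{proposition}

\begin{proof}
For $V=\bC$ this is \cite[Theorem 1.1]{Ga1}. The general case follows from the structure of that proof. Ganatra constructs a category $\cW^2$ whose objects are the products $L_i\times L_j$ and the diagonal $\Delta$, with $H^*\hom(\Delta,\Delta)=SH^*(X)$. He also constructs a functor $\mathbf M$ from $\cW^2$ to bimodules. It sends products to tensor products of Yoneda modules and $\Delta$ to $A$, and it induces the closed--open map on endomorphisms of $\Delta$. By \cite[Theorem 1.5]{Ga1}, the products split-generate $\Delta$ and $\mathbf M$ is cohomologically fully faithful.

Let $\Delta_V$ be the diagonal with the local system $V$, and allow it only as the last label in an operation. Count the same curves as in \cite{Ga1}, each weighted by parallel transport along the segment labelled $\Delta_V$. This defines a $\cW^2$-module $\hom(-,\Delta_V)$, whose value on $\Delta$ computes $SH^*(X;V)$, and a morphism of modules
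\[
m_V\colon\hom(-,\Delta_V)\longrightarrow\hom(\mathbf M(-),A\otimes V).
\]
All these operations are linear in $V$, so its dimension plays no role.

Evaluate $m_V$ on $L_i\times L_j$. The source is generated by chords between $L_i$ and $L_j$ with coefficients in $V$. By the Yoneda lemma, so is the target. Trivialize $V$ along each chord using the chosen path to $L_j$. The curves involved are discs in $X$ with boundary on simply connected Lagrangians, so parallel transport respects these trivializations. Hence $m_V=m_\bC\otimes\mathrm{id}_V$ on this object, and it is a quasi-isomorphism.

A morphism of modules which is a quasi-isomorphism on split-generators is a quasi-isomorphism. Evaluating on $\Delta$ gives the isomorphism. It preserves weights because the curves provide homologies between their asymptotes. It is natural in $V$ at the chain level.
\end{proof}

\subsection{Finiteness}
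Choose a smooth projective compactification of $X$ whose boundary $\bigcup D_i$ has simple normal crossings and supports an ample divisor with positive coefficients. Let $\mu_i\in H_X$ be the meridian of $D_i$. Let $\Trop(X)\subset H_X\otimes\bR$ be the union of the cones spanned by $\{\mu_i\}_{i\in I}$, over all $I$ with $\bigcap_{i\in I}D_i\neq\emptyset$. For a unit $f$, we write $[f]\in H^1(X;\bZ)$ for the class of $d\log f/2\pi\sqrt{-1}$. Thus $[f](\mu_i)=\ord_{D_i}f$.

\begin{lemma}\label{lm:closed}
Suppose that the units $f_1,\dots,f_N$ embed $X$ as a closed subvariety of a torus. If $\bigcap_{i\in I}D_i\ne\emptyset$ and the numbers $v_i\ge0$, $i\in I$, are not all zero, then some $[f_k]$ is nonzero on $\sum v_i\mu_i$.
\end{lemma}

\begin{proof}
Otherwise there is an integral counterexample $(v_i)$. Along an arc which meets the boundary with contact orders $v_i$, all the $f_k$ have nonzero finite limits. The arc then converges in $X$, a contradiction.
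\end{proof}

\begin{definition}
Let $\Lambda$ be a torsion-free quotient of $H_X$. We call $X$ \emph{$\Lambda$-finite} if it has finite volume, or if it is very affine and $\Lambda=H_X$.
\end{definition}

The following is proved in the Appendix. Subscripts denote weights in $\Lambda$.

\begin{proposition}\label{pr:finite}
Let $X$ be $\Lambda$-finite.
\begin{enumerate}
\item Each $H^j(A)_\lambda$ is finite-dimensional.
\item The map $H^j(X;V)\to SH^j(X;V)_0$ is an isomorphism for $j\le1$.
\item If $X$ is very affine and $\Lambda=H_X$, then (2) holds for all $j$, and each $H^*(A)_\lambda$ is finite-dimensional. The weights of $H^*(A)$ lie within bounded distance of $\varepsilon\Trop(X)$, where the sign $\varepsilon$ depends only on conventions.
\end{enumerate}
\end{proposition}

\begin{corollary}\label{cr:ring}
A graded equivalence between very affine varieties induces a ring isomorphism $H^*(X;\bC)\cong H^*(Y;\bC)$. On $H^1=\Hom(\Lambda,\bC)$ it is the identity.
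\end{corollary}

\begin{proof}
Take the weight zero part of $HH^*(A)\cong\Ext^*(P,P)\cong HH^*(B)$. A homomorphism $\alpha\colon\Lambda\to\bC$ defines an extension of the trivial representation by itself. Apply the connecting homomorphism to the unit. Proposition \ref{pr:CO} shows that $\alpha\in H^1(X)$ corresponds to the derivation of $A$ which is multiplication by $\alpha(\lambda)$ in weight $\lambda$, and likewise for $B$. The same formula defines an operator on $P$, which shows that the two derivations have the same image in $\Ext^1(P,P)$.
\end{proof}

\section{Coverings of dg categories}
In this section, we prove that rigid modules lift to coverings whose group has trivial radical.

\subsection{Finite modules}
Let a group $K$ act on a small dg category $\cD$ over $\bC$, freely on objects. Modules are always regarded in the derived category. Modules over the orbit category $\cD/K$ are $K$-equivariant $\cD$-modules. For $\pi\colon\cD\to\cD/K$, the pullback $\pi^*$ has a left adjoint $\pi_!$ and a right adjoint $\pi_*$, given by the sum and the product over fibres. We have $\pi^*\pi_!M=\bigoplus_{g\in K}gM$.

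A module $M$ is \emph{finite} if every $H^j(M(x))$ is finite-dimensional. A finite module is endofinite. By \cite{KR} it is therefore a direct sum of indecomposables with local endomorphism rings. The decomposition is unique and contains every indecomposable summand; see also \cite{Bre}. All multiplicities are finite. The local rings act on nonzero finite-dimensional spaces, so their residue fields are $\bC$.

If $P$ is a finite module over $\cD/K$, then $K$ permutes the isomorphism classes of indecomposable summands of $\pi^*P$. Stabilizers will refer to this action. The first lemma is a derived form of a standard fact from \cite{Gab}.

\begin{lemma}\label{lm:gabriel}
Let $P$ be finite and indecomposable. If an indecomposable summand $M$ of $\pi^*P$ has trivial stabilizer, then $P\cong\pi_!M$.
\end{lemma}

\begin{proof}
The modules $gM$ are pairwise nonisomorphic summands of a finite module. So for given $j$ and $x$ only finitely many $H^j(gM(x))$ are nonzero, and $\pi_!M\cong\pi_*M$. The inclusion and projection of $M$ give, by adjunction, maps $\pi_!M\to P\to\pi_*M$. The pullback of the composite is a matrix indexed by $K$. Its diagonal entries are identities, and its other entries are maps between nonisomorphic indecomposables. Each finite principal submatrix is therefore invertible. Hence the composite is a quasi-isomorphism, and $\pi_!M$ is a nonzero summand of $P$.
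\end{proof}

\begin{lemma}\label{lm:trace}
Let $P$ be finite with $\Ext^1(P,P)=0$. Every homomorphism $\alpha\colon K\to\bC$ vanishes on the stabilizer of every indecomposable summand $M$ of $\pi^*P$.
\end{lemma}

\begin{proof}
Twist the equivariant structure of $\pi^*P\oplus\pi^*P$ by the unipotent matrices with off-diagonal entry $\alpha(g)$. This gives an extension of $P$ by itself, which splits. Pulling back a splitting, we obtain $h\in\End(\pi^*P)$ such that $g\cdot h=h-\alpha(g)$ for all $g\in K$.

Consider the quotient of $\Hom(M,\pi^*P)$ by the subspace of maps which are not split injections. Its dimension $r$ is the multiplicity of $M$, so $0<r<\infty$. Let $t_M$ denote the trace of an endomorphism of $\pi^*P$ on this quotient. It depends only on the isomorphism class of $M$, and $t_{gM}(g\cdot h)=t_M(h)$. If $gM\cong M$, we get $t_M(h)-r\alpha(g)=t_M(h)$.
\end{proof}

\subsection{Lifting rigid modules}

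\begin{proposition}\label{pr:lift}
Assume $\rad K=1$. Let $P$ be a finite indecomposable module over $\cD/K$ with $\Ext^1(P,P)=0$. Then $P\cong\pi_!M$, where $M$ is indecomposable and its translates are pairwise nonisomorphic.
\end{proposition}

\begin{proof}
Call a normal subgroup $N\subset K$ \emph{admissible} if $K/N$ is torsion-free and $P$ is the pushforward of a module $M_N$ over $\cD/N$. The group $K$ is admissible. Let $N$ be the intersection of all admissible subgroups. Then $K/N$ is torsion-free.

Let $M$ be an indecomposable summand of the pullback of $P$ to $\cD/N$. For admissible $N'$, this pullback is the direct sum, indexed by $K/N'$, of the translates of the pullback of $M_{N'}$. The module $M$ occurs in a finite nonempty set of these terms, and its stabilizer preserves that set. Hence the stabilizer has finite image in $K/N'$, and this image is trivial. As $N'$ was arbitrary, $M$ has trivial stabilizer in $K/N$. By Lemma \ref{lm:gabriel}, $P$ is the pushforward of $M$.

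By adjunction, $\Ext^1(M,M)$ is a summand of $\Ext^1(P,P)=0$. Let $N_1$ be the intersection of the kernels of all homomorphisms $N\to\bQ$. It is normal in $K$, and $K/N_1$ is torsion-free. Apply Lemmas \ref{lm:trace} and \ref{lm:gabriel} to $M$ and the action of $N/N_1$ on $\cD/N_1$. They show that $M$ is a pushforward from $\cD/N_1$. Thus $N_1$ is admissible, so $N_1=N$. This means $\Hom(N,\bQ)=0$, and hence $N=1$.
\end{proof}

\section{Reconstruction of the fundamental group}
In this section, we prove Theorem \ref{th:C}. Let $P$ be a $\Lambda$-graded equivalence between $X$ and $Y$. Put
\[
Q=\pi_1(X)/\rad\pi_1(X),\qquad Q'=\pi_1(Y)/\rad\pi_1(Y).
\]
Both groups surject onto $\Lambda$. Let $K$ and $K'$ be the kernels, and let $\Gamma_\Lambda=Q\times_\Lambda Q'$.

\subsection{Graded equivalences}
Let $\cD$ be the covering category of $A\otimes B^{op}$ with set of objects $Q\times Q'$. Its modules are the bimodules graded by $Q\times Q'$, with $A$ acting on the first index and $B$ on the second. The group $\Gamma=Q\times Q'$ acts freely on $\cD$ by shifting the grading. Modules over $\cD/\Gamma_\Lambda$ are $\Lambda$-graded bimodules, so $P$ is one of them.

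For a subgroup $\Gamma_1\subset\Gamma_\Lambda$, let $P_{\Gamma_1}$ be the pullback of $P$ to $\cD/\Gamma_1$. Let $M$ be its pullback to $\cD$, and let $\cI$ be the set of isomorphism classes of indecomposable summands of $M$.

\begin{lemma}\label{lm:oneside}
Assume that $X$ is $\Lambda$-finite. Then $P$ is finite, and $\Ext^j(P_{K'},P_{K'})$ is $\bC$ for $j=0$ and vanishes for $j<0$ and $j=1$. Moreover $M=\bigoplus_{g\in K'}gM_0$, with pairwise nonisomorphic indecomposable terms. In particular, $K'$ acts simply transitively on $\cI$.
\end{lemma}

\begin{proof}
The module $P$ is perfect over $A$, so it is finite by Proposition \ref{pr:finite}. Modules over $\cD/K'$ are bimodules graded by $Q\times\Lambda$. Tensoring on the right with $P^{-1}$ is an equivalence from these to $A$--$A$ bimodules graded by $Q\times\Lambda$. It takes $P_{K'}$ to the pullback $\pi^*A$ of the $\Lambda$-graded diagonal bimodule.

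In weight $\lambda$, the bimodule $\pi_*\pi^*A$ consists of all functions $Q\to A_\lambda$. Since $H^j(A)_\lambda$ is finite-dimensional, it is quasi-isomorphic to $A\otimes\bC^Q$, where $\bC^Q$ is the representation on all functions on $Q$. Hence
\begin{equation}\label{eq:ext}
\Ext^j(P_{K'},P_{K'})=HH^j(A,A\otimes\bC^Q)_0=SH^j(X;\bC^Q)_0 .
\end{equation}
For $j\le1$ this is $H^j(X;\bC^Q)$, the cohomology of the connected covering of $X$ with group $Q$. That covering has fundamental group $\rad\pi_1(X)$, so its $H^1$ vanishes. Now apply Proposition \ref{pr:lift} to $K'$.
\end{proof}

\begin{theorem}\label{th:pi1}
If $X$ and $Y$ are $\Lambda$-finite, a $\Lambda$-graded equivalence gives an isomorphism $\theta\colon Q\to Q'$ commuting with the maps to $\Lambda$.
\end{theorem}

\begin{proof}
The group $\Gamma_\Lambda$ acts on $\cI$. By Lemma \ref{lm:oneside} and its symmetric counterpart, both $K'$ and $K$ act simply transitively. So the stabilizer of a point maps isomorphically to $\Gamma_\Lambda/K'=Q$ and to $\Gamma_\Lambda/K=Q'$. It is the graph of $\theta$.
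\end{proof}

\subsection{Arbitrary equivalences}

\begin{proposition}\label{pr:auto}
If $X$ has finite volume and $Y$ is very affine, every equivalence $\cW(X)\simeq\cW(Y)$ can be given the structure of a graded equivalence.
\end{proposition}

\begin{proof}
Apply Lemma \ref{lm:oneside} with $\Lambda=0$. The group $Q'$ acts simply transitively on $\cI$. Hence the stabilizer in $\Gamma$ of a point is the graph of a homomorphism $\theta\colon Q\to Q'$.

We have $\Ext^j(M,M)=\prod_{g\in Q'}\Ext^j(gM_0,M)$, and each factor is $\Ext^j(P_{Q'},P_{Q'})$ by adjunction. So $\Ext^{<0}(M,M)=0$ and $\End(M)=\bC^{\cI}$. For $\Gamma_1\subset\Gamma$, the derived endomorphisms of $P_{\Gamma_1}$ are the homotopy invariants of those of $M$. It follows that
\begin{equation}\label{eq:end}
\End(P_{\Gamma_1})=\bC^{\cI/\Gamma_1}.
\end{equation}

The cohomology of $B$ is finite-dimensional in each degree, since $B$ is the endomorphism algebra of a perfect $A$-module. The computation \eqref{eq:ext} thus gives $\End(P_Q)=SH^0(Y;\bC^{Q'})$. This ring is graded by $H_Y$, and its weight zero part is $\bC$ by Proposition \ref{pr:finite}. It is commutative and reduced by \eqref{eq:end}. Choose an ordering of $H_Y$ and look at the highest and lowest terms of an idempotent: both must have weight zero. So $Q$ is transitive on $\cI$, and $\theta$ is surjective.

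Now put $\Lambda=H_Y$, regarded as a quotient of $Q$ through $\theta$. Then $\cI/\Gamma_\Lambda$ is a torsor under $\Gamma/\Gamma_\Lambda=\Lambda$. By \eqref{eq:end}, the module $P_{\Gamma_\Lambda}$ has an indecomposable summand with trivial stabilizer in $\Lambda$, and $P$ is indecomposable. Lemma \ref{lm:gabriel} shows that $P$ is isomorphic to a $\Lambda$-graded bimodule. Its inverse, the dual of a perfect module, inherits the grading. Both varieties are $\Lambda$-finite, so Theorem \ref{th:pi1} shows that $H_X\to\Lambda$ is an isomorphism.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:C}]
In case (1), apply Theorem \ref{th:pi1} with $\Lambda=H_X=H_Y$. If both varieties have finite volume, apply it with $\Lambda=0$. In the remaining case, apply Proposition \ref{pr:auto} first.
\end{proof}

\section{Configurations of functions}
In this section, we construct the open sets of Theorem \ref{th:A} and transport functions along a graded equivalence. Write
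\[
C=\bP^1\setminus\{0,1,\infty\},\qquad \cM=\{(x,y)\in C\times C\mid x\ne y\}.
\]
A \emph{pair} on a variety is a dominant morphism $(x,y)$ to $\cM$. Equivalently, $x$ and $y$ are algebraically independent and $x,1-x,y,1-y,x-y$ are units.

\subsection{Belyi configurations}
Let $R$ be a smooth finitely generated domain over $\Qbar$, of dimension at least two.

\begin{definition}\label{df:belyi}
A \emph{Belyi configuration} in $R$ consists of a finite subset $\Sigma\subset R$, elements $p,q\in\Sigma$, and a nonconstant map $\beta\colon\bP^1\to\bP^1$ over $\Qbar$ which is unramified over $C$, such that:
\begin{enumerate}
\item The $\Qbar$-algebra $R$ is presented by the generators $\Sigma$ and the following relations: the values of the constants in $\Sigma$; all identities $uv=w$ in $\Sigma$; and all identities $u+v=w$ in $\Sigma$ with $u,v\neq0$ and $u/v$ nonconstant.
\item The functions $p,q$ are algebraically independent, and each of $\Qbar(p)$, $\Qbar(q)$ is algebraically closed in the fraction field of $R$.
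\item The set $S=\beta^{-1}\{0,1,\infty\}$ contains $0,1,\infty$, and $\Sigma\cap\Qbar=S\setminus\{\infty\}$.
\end{enumerate}
Its \emph{complement} $U\subset\Spec R$ is the open set where the elements of $\Sigma$ take distinct values and $\beta(p)\neq\beta(q)$.
\end{definition}

The ring of functions on $U$ is generated by the units
\begin{equation}\label{eq:units}
u-v\quad(u\ne v\text{ in }\Sigma),\qquad\beta(p)-\beta(q)
\end{equation}
and their inverses. Hence $U$ is very affine.

\begin{lemma}\label{lm:exist}
Every such $R$ has a Belyi configuration.
\end{lemma}

\begin{proof}
Take algebraically independent $f,g\in R$. By Bertini's theorem, $\Qbar(f+cg)$ is algebraically closed in the fraction field for all but finitely many $c\in\Qbar$. Two such values give $p$ and $q$.

Choose a finite presentation of $R$ whose generators include $p,q$. Evaluate each defining polynomial by a sequence of additions and multiplications. Let $\Sigma$ contain $0$, $1$, the generators, the coefficients and all intermediate results. Whenever a sum $u+v$ with $u=\lambda v$ and $\lambda\in\Qbar$ occurs, add the constants $\lambda$ and $1+\lambda$. That step then follows from two multiplications. Thus (1) holds, and it persists if further constants are added. Belyi's theorem \cite{Bel} gives $\beta$ such that $S$ contains $\infty$ and all the constants used. Add the remaining finite points of $S$ to $\Sigma$.
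\end{proof}

\subsection{Transporting pairs}
From here to the end of Section 6, $U$ is the complement of a Belyi configuration, $Y$ is a smooth very affine variety, and $P$ is a graded equivalence between them. Using Corollary \ref{cr:ring}, we identify $H^*(U;\bC)$ with $H^*(Y;\bC)$. This identifies the lattices $H^1(-;\bZ)$.

We recall some Hodge theory \cite{Del}. Global logarithmic forms are closed and inject into cohomology. In particular, a unit of class zero is constant. Deligne's splitting gives a ring homomorphism $\ell$ from $H^*(Y;\bC)$ to logarithmic forms, which is the identity on their classes. In degree one its kernel is the Hodge component of type $(0,1)$. So $\ell$ preserves residues and is injective on $H^1(Y;\bR)$.

\begin{lemma}\label{lm:unique}
Let $f,g\colon Y\to C$ be nonconstant, with $([f],[1-f])=c\,([g],[1-g])$ for a scalar $c$. Then $f=g$ and $c=1$.
\end{lemma}

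\begin{proof}
We have $1-1/f=d\log f/d\log(1-f)=d\log g/d\log(1-g)=1-1/g$.
\end{proof}

\begin{lemma}\label{lm:web}
For each pair $(x,y)$ on $U$ there are a pair $(x',y')$ on $Y$ and $\kappa\in\bQ^\times$ such that the classes of $x',1-x',y',1-y',x'-y'$ are $\kappa$ times those of $x,1-x,y,1-y,x-y$.
\end{lemma}

\begin{proof}
The five classes on $U$ are linearly independent. Let $\alpha_1,\eta_1,\alpha_2,\eta_2,\gamma$ be their images under $\ell$, in the order listed. These forms are linearly independent over $\bR$. The Steinberg relations for $x$, $y$, $x/y$ and $(1-x)/(1-y)$ give
\begin{equation}\label{eq:web}
\alpha_i\wedge\eta_i=0,\qquad(\alpha_1-\alpha_2)\wedge(\gamma-\alpha_2)=0,\qquad(\eta_1-\eta_2)\wedge(\gamma-\eta_2)=0 .
\end{equation}

Suppose first that $\alpha_1\wedge\alpha_2=0$. Then the five forms have pairwise zero products, and they span at least three dimensions over $\bC$. By the logarithmic Castelnuovo--de Franchis theorem \cite{Bau,Ara}, they are pulled back from logarithmic forms along a morphism from $Y$ to a smooth curve. The five real classes then also come from this curve: in the quotient of $H^1(Y)$ by its cohomology they are real and of type $(0,1)$, hence zero. Their products therefore span at most one dimension. But $[x][y]$ and $[x][1-y]$ are independent. So $\alpha_1\wedge\alpha_2\ne0$.

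By \eqref{eq:web} there are rational functions $f_i,r,r'$ with
\[
\alpha_i=f_i\eta_i,\qquad\gamma=r\alpha_1+(1-r)\alpha_2=r'\eta_1+(1-r')\eta_2 .
\]
Comparing coefficients gives $rf_1+(1-r)f_2=1$. Since $\alpha_i\neq\eta_i$, we have $f_i\ne1$. Hence $f_1\neq f_2$ and $r=(1-f_2)/(f_1-f_2)$. All the forms are closed, so $df_i=h_i\alpha_i$ with $dh_i\wedge\alpha_i=0$. The equation $d\gamma=0$ becomes
\[
\frac{h_1}{1-f_1}=\frac{h_2}{1-f_2}.
\]
The differential of this function is proportional to both $\alpha_1$ and $\alpha_2$, so the function is a constant $c$. If $c=0$, then $f_1,f_2,r$ are constant and the five forms lie in a complex plane. This contradicts their independence over $\bR$.

Put $x'=1/(1-f_1)$ and $y'=1/(1-f_2)$. Then $x'/(x'-y')=r$, and direct computation gives
\[
d\log x'=c\alpha_1,\quad d\log(1-x')=c\eta_1,\quad d\log y'=c\alpha_2,\quad d\log(1-y')=c\eta_2,
\]
and $d\log(x'-y')=c\gamma$. These forms are regular on $Y$, so $(x',y')$ is a pair. Comparing residues along a zero of $x'$ shows that $\kappa=c/2\pi\sqrt{-1}$ is rational. The injectivity of $\ell$ on real classes finishes the proof.
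\end{proof}

By Lemma \ref{lm:unique}, the function $x'$ and the number $\kappa$ depend only on $x$, and not on $y$.

\subsection{Transporting the configuration}

\begin{proposition}\label{pr:config}
There are $\kappa\in\bQ^\times$ and regular functions $u'$ on $Y$, for $u\in\Sigma$, with $0'=0$ and $1'=1$, such that for $u\neq v$ the difference $u'-v'$ is a unit of class $\kappa[u-v]$.
\end{proposition}

\begin{proof}
Algebraic dependence is an equivalence relation on the nonconstant elements of $\Sigma$, with at least two classes. So any two of them are joined by a chain of independent pairs. Applying Lemma \ref{lm:web} to all independent pairs gives functions $u'$ and a single number $\kappa$. The assertion holds for $u$ nonconstant and $v$ equal to $0$, to $1$, or to an element independent of $u$.

Let $s\in\Sigma\setminus\{0,1\}$ be a constant. For independent $u,v$, apply Lemma \ref{lm:web} to $(u/s,v/s)$, and call the result $(\tilde x,\tilde y)$. Lemma \ref{lm:unique} shows that $\tilde x/\tilde y=u'/v'$ and that the scalar is again $\kappa$. Hence $(\tilde x,\tilde y)=(u'/s',v'/s')$ for a constant $s'$. So $u'-s'$ is a unit of class $\kappa[u-s]$, and similarly for $v$. This property for $u$ alone determines $s'$. By the existence of chains, $s'$ does not depend on the pair. Distinct constants remain distinct, since the classes $[u-s]$ are distinct.

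Finally, let $u\ne v$ be nonconstant and dependent. Choose $w\in\Sigma$ independent of them, and $t\in\{0,1\}$ such that $(u-t)/(v-t)$ is nonconstant. Then
\[
x=\frac{u-t}{v-t},\qquad y=\frac{w-t}{v-t}
\]
is a pair. Apply Lemma \ref{lm:unique} to $y'$ and to $x'/y'$. It gives $y'=(w'-t)/(v'-t)$ and $x'/y'=(u'-t)/(w'-t)$, with scalar $\kappa$. Therefore $1-x'=(v'-u')/(v'-t)$, which proves the assertion for $u,v$.
\end{proof}

\begin{lemma}\label{lm:relations}
If $s'=s$ for all constants $s\in\Sigma$, then $u\mapsto u'$ extends to a homomorphism of $\Qbar$-algebras $R\to\mathcal O(Y)$.
\end{lemma}

\begin{proof}
We check the relations of Definition \ref{df:belyi}. Let $w=uv$. We may assume that $u$ is nonconstant and $v\neq0,1$. Since $w-v=v(u-1)$, comparison of classes gives constants $a,b$ with $w'=au'v'$ and $w'-v'=bv'(u'-1)$. Then $au'-1=b(u'-1)$, so $a=b=1$.

Let $w=u+v$ with $u/v$ nonconstant. Now $w'-u'=av'$ and $w'-v'=bu'$. Thus $(1-b)u'=(1-a)v'$. As $u'/v'$ is nonconstant, $a=b=1$.
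\end{proof}

\section{Reconstruction of the variety}
In this section, we show that $s'=s$ for all the constants, and we deduce that $Y\cong U$. From now on
\[
x=\beta(p),\qquad y=\beta(q).
\]
This is a pair on $U$. Let $(x',y')$ and $\kappa_\beta$ be given by Lemma \ref{lm:web}. We keep the notation $\kappa$ and $u'$ of Proposition \ref{pr:config}.

\subsection{Positivity}
This step uses the Fukaya category once more. Topology alone cannot distinguish $U$ from its complex conjugate.

\begin{lemma}\label{lm:positive}
The numbers $\kappa$ and $\kappa_\beta$ are positive.
\end{lemma}

\begin{proof}
Let $\tau\subset\bR^2$ be the union of the rays through $(1,0)$, $(0,1)$ and $(-1,-1)$. Note that $\tau\cap-\tau=\{0\}$. A point $\nu$ of $\Trop$ acts on units as a monomial valuation. So $([f](\nu),[1-f](\nu))\in\tau$ for every morphism $f$ to $C$.

The functions $x$ and $1-x$ are monomials in the $p-s$, $s\in S\setminus\{\infty\}$. Evaluate $([x'],[1-x'])$ on the meridian of a divisor along which $p'$ vanishes. The result is a positive multiple of $(\kappa_\beta/\kappa)(\ord_0\beta,\ord_0(1-\beta))$, and it lies in $\tau$. The last vector is a nonzero point of $\tau$, since $0\in S$. Hence $\kappa$ and $\kappa_\beta$ have the same sign.

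Suppose that both are negative, and let $\nu\in\Trop(U)\cap\Trop(Y)$. Let $f$ be $x/y$, or a nonconstant ratio of two elements of $\Sigma$. Then $([f](\nu),[1-f](\nu))$ lies in $\tau$ as seen on $U$, and in $-\tau$ as seen on $Y$. So it vanishes. It follows that the classes of all the units \eqref{eq:units} vanish on $\nu$. By Lemma \ref{lm:closed}, $\nu=0$.

The bimodule $P$ is perfect on both sides. By Proposition \ref{pr:finite}(3), the weights of $H^*(P)$ lie within bounded distance of both $\varepsilon\Trop(U)$ and $\varepsilon\Trop(Y)$. These are finite unions of polyhedral cones which meet only at the origin. So there are finitely many weights, and $H^*(P)$ is finite-dimensional. Since $P$ split-generates $A$, the category $\cW(U)$ is proper. It is nonzero, because $HH^0(A)_0=\bC$. But the wrapped Fukaya category of a Weinstein manifold of positive dimension is either zero or non-proper \cite{Ga2}.
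\end{proof}

\subsection{Centralizers}
Let $F=\pi_1(C)$, a free group of rank two, and let $\Pi=\pi_1(\cM)$. The two projections induce $\pr_1,\pr_2\colon\Pi\to F$. Their kernels are free of rank three, so $\rad\Pi=1$. Let $\delta\in\Pi$ be a meridian of the diagonal. We use without comment that finite index subgroups of $F$ have trivial centralizer.

\begin{lemma}\label{lm:central}
Let $g\in\Pi$ centralize a subgroup $Z$ whose image under $\pr_1$ or $\pr_2$ has finite index. If $g$ is zero in $H_1(\cM;\bQ)$, then $g=1$. If its class is a nonzero multiple of that of $\delta$, then $\pr_1|_Z$ and $\pr_2|_Z$ are conjugate.
\end{lemma}

\begin{proof}
By symmetry, assume that $\pr_1(Z)$ has finite index. Then $\pr_1(g)=1$, so $g$ lies in the fundamental group of the fibre, a sphere with four punctures. Its conjugacy class there is fixed by the monodromy of $\pr_1(Z)$. The monodromy identifies $F$ with the pure mapping class group of the fibre, so $\pr_1(Z)$ contains a pseudo-Anosov class. Such a class fixes only the conjugacy classes of powers of peripheral loops; see \cite{FM} for both facts. The four peripheral loops have nonzero and pairwise nonproportional classes in $H_1(\cM;\bQ)$. This proves the first claim.

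In the second case we may assume that $g=\delta^m$ with $m\ne0$. Let $\Pi_\delta$ be the image of the fundamental group of a punctured tubular neighbourhood of the diagonal. It centralizes $\delta$ and surjects onto $F$. The centralizer of $\delta^m$ in the fibre group is $\langle\delta\rangle$, so its centralizer in $\Pi$ is $\Pi_\delta$. The two projections are conjugate on $\Pi_\delta$.
\end{proof}

\subsection{Fixing the constants}
Theorem \ref{th:pi1} gives a surjection $\theta\colon\pi_1(U)\to\pi_1(Y)/\rad\pi_1(Y)$ which is the identity on $H_U=H_Y$. Since $\rad\Pi=1$, we can define
\[
\Phi=(x',y')_*\circ\theta\colon\pi_1(U)\to\Pi,\qquad\psi_i=\pr_i\circ\,\Phi .
\]
On rational first homology, $\Phi$ is $\kappa_\beta\cdot(x,y)_*$. Each $\psi_i$ has image of finite index, because $x'$ and $y'$ are dominant.

Let $C_S=\bP^1\setminus S$, and regard $F_S=\pi_1(C_S)$ as a finite index subgroup of $F$ through the covering $\beta$. The morphism $(p,q)\colon U\to C_S\times C_S$ is dominant.

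We will use the following construction. Given an irreducible curve $E\subset C_S\times C_S$, extend its valuation to a divisorial valuation of $\bC(U)$. Realize this by a divisor $D$ on a smooth birational model. After shrinking $D$, a punctured tubular neighbourhood $T$ of it lies in any prescribed dense open subset of $U$. The meridian $\mu$ of $D$ is central in $\pi_1(T)$, and $\pi_1(T)$ surjects onto $\pi_1(D)$. Since $D$ dominates $E$, the image of $\pi_1(D)$ has finite index in the fundamental group of any smooth open subset of $E$ to which $D$ maps.

\begin{proposition}\label{pr:belyi}
We have $\kappa=\kappa_\beta=1$ and $s'=s$ for all constants $s\in\Sigma$. Moreover $x'=\beta(p')$ and $y'=\beta(q')$.
\end{proposition}

\begin{proof}
\emph{Step 1: there are homomorphisms $e_i\colon F_S\to F$ with $\psi_1=e_1p_*$ and $\psi_2=e_2q_*$.}
Over a dense Zariski open set $C^\circ\subset C_S$, both $p$ and $q$ are topological fibre bundles. Their fibres are connected by Definition \ref{df:belyi}(2). The group $\pi_1(p^{-1}C^\circ)$ surjects onto $\pi_1(U)$. The image of the fibre group under $\psi_1$ is finitely generated and normal in a finite index subgroup of $F$. It is zero in $H_1(F)$, so it has infinite index. By Schreier's theorem it is trivial. Thus $\psi_1$ factors through $\pi_1(C^\circ)$, and the same holds for $\psi_2$.

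Let $s\in C_S\setminus C^\circ$, and apply the construction above to $E=\{s\}\times C_S$. The group $\psi_2(\pi_1(T))$ has finite index in $F$. The pair $(x,y)$ sends the generic point of $D$ into $\cM$, so $\Phi(\mu)$ is homologically trivial. By Lemma \ref{lm:central}, $\Phi(\mu)=1$. Now $p_*\mu$ is conjugate to a positive power of the loop around $s$, and $F$ is torsion-free. So this loop is killed. Hence $\psi_1$ factors through $F_S$. The argument for $\psi_2$ is symmetric.

\emph{Step 2: $e_1$ extends to an inner automorphism of $F$.}
Let $g\in F$. The curve $\{\beta(p)=\beta(q)\}\subset C_S\times C_S$ is a finite covering of $C$. It has a component $E$ with fundamental group $F_S\cap g^{-1}F_Sg$, on which the two projections induce $h\mapsto h$ and $h\mapsto ghg^{-1}$, up to conjugation in $F_S$. Apply the construction to $E$. The class of $\Phi(\mu)$ is now a nonzero multiple of that of $\delta$. By Lemma \ref{lm:central} there is $c_g\in F$ with
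\[
e_2(ghg^{-1})=c_g\,e_1(h)\,c_g^{-1}
\]
for all $h$ in a finite index subgroup of $F$. Put $d(g)=c_1^{-1}c_g$. Then
\[
e_1(ghg^{-1})=d(g)\,e_1(h)\,d(g)^{-1}
\]
for all $h$ in a finite index subgroup. This property determines $d(g)$, because $e_1$ has image of finite index. Therefore $d\colon F\to F$ is a homomorphism extending $e_1$, and $\psi_1=d\circ x_*$.

The image of $d$ has finite index and is generated by two elements, so it is $F$. Since $F$ is Hopfian, $d$ is an automorphism. It acts on $H_1(F)$ as the scalar $\kappa_\beta$, so $\kappa_\beta=1$ by Lemma \ref{lm:positive}. By Nielsen's theorem $\operatorname{Out}(F)=GL_2(\bZ)$, the automorphism $d$ is inner.

\emph{Step 3: conclusion.}
We have shown that $x'_*\theta$ is conjugate to $\beta_*p_*$. As $\theta$ is surjective, $x'$ lifts along the finite \'etale map $\beta$ to a morphism $\tilde p\colon Y\to C_S$ with $\tilde p_*\theta=p_*$. Thus $[\tilde p-s]=[p-s]$ for all $s\in S\setminus\{\infty\}$. Taking $s=0,1$, Lemma \ref{lm:unique} gives $\tilde p=p'$ and $\kappa=1$. For general $s$, the units $p'-s$ and $p'-s'$ now have the same class, so $s'=s$. Finally $x'=\beta(p')$, and by symmetry $y'=\beta(q')$.
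\end{proof}

\subsection{The isomorphism}

\begin{theorem}\label{th:belyi}
Let $U$ be the complement of a Belyi configuration and let $Y$ be a smooth very affine variety, both equipped with volume forms. If there is a graded equivalence $\cW(U)\simeq\cW(Y)$, then $Y\cong U$.
\end{theorem}

\begin{proof}
By Lemma \ref{lm:relations} and Proposition \ref{pr:belyi}, there is a morphism $\varphi\colon Y\to\Spec R$ with $\varphi^*u=u'$. All the functions \eqref{eq:units} pull back to units, so $\varphi$ maps $Y$ into $U$.

The dimension of a smooth very affine variety is the top degree of its cohomology. Indeed, the variety is affine, and the product of the classes of algebraically independent units is nonzero. So $\dim Y=\dim U=n$. Choose algebraically independent $u_1,\dots,u_n\in\Sigma$. Then $[u_1']\cdots[u_n']=[u_1]\cdots[u_n]\ne0$, so $\varphi$ is dominant.

Consequently $\varphi^*$ is injective on $H^1(-;\bQ)$. The Betti numbers agree, so it is an isomorphism of mixed Hodge structures. Rational classes of type $(1,1)$ in $H^1$ are exactly the rational multiples of classes of units. Hence every unit on $Y$ has a power which is pulled back from a unit on $U$. Since $\mathcal O(Y)$ is generated by finitely many units, $Y$ is a closed subvariety of a finite \'etale cover of $U$. By dimension it is a component of that cover. So $\varphi$ is finite \'etale, and
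\[
\chi(U)=\chi(Y)=\deg\varphi\cdot\chi(U).
\]

It remains to see that $\chi(U)\ne0$. By \cite[Theorem 1]{Huh}, $(-1)^n\chi(U)$ is the number of zeros on $U$ of a generic complex linear combination of the forms $d\log f$, where $f$ runs over the units. Take a point $\xi\in U$ at which $u_1,\dots,u_n$ are local coordinates. The form
\[
\sum_i\bigl(u_i(\xi)\,d\log u_i+(1-u_i(\xi))\,d\log(u_i-1)\bigr)
\]
has a nondegenerate zero at $\xi$, which persists under perturbation. Thus $\chi(U)\neq0$ and $\deg\varphi=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:A}]
Choose a smooth affine open set $\Spec R\subset X$ with a volume form, which in case (2) we take to be $\Omega$. Let $U$ be the complement of a Belyi configuration in $R$, as in Lemma \ref{lm:exist}. Part (1) is Theorem \ref{th:belyi}. Part (2) follows from it and Proposition \ref{pr:auto}.
\end{proof}

\section{Tropical descriptions revisited}
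In this section, we prove Corollary \ref{cr:B}.

\subsection{Galois conjugates}
Given $\sigma\ne1$, choose an elliptic curve $E$ over $\Qbar$ whose $j$-invariant is moved by $\sigma$. Let $Z$ be a curve of genus two over $\bQ$. Let $U\subset E\times Z$ be given by Theorem \ref{th:A}(2). An equivalence $\cW(U)\simeq\cW(U^\sigma)$ would make $E\times Z$ birational to $E^\sigma\times Z$ over $\bC$. This is impossible, since their Iitaka fibrations have fibres $E$ and $E^\sigma$.

Embed $U$ in a torus over $\Qbar$, and use the conjugate embedding for $U^\sigma$. The initial ideals of the two varieties are conjugate. Hence their tropical varieties and multiplicities coincide. This proves part (1).

\subsection{Line arrangements}
Let $\omega=e^{2\pi\sqrt{-1}/3}$ and $L=\{0,1,2,3,\omega\}$. In $R=\Qbar[p,q]$ take
\[
\Sigma=\{0,1,\omega,\omega^2,q,\omega q\}\cup\{p+\lambda q\mid\lambda\in L\},\qquad\beta(t)=t^3 .
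\]
This is a Belyi configuration: each of its linear forms is obtained from $p$ and $q$ by multiplying $q$ by $\omega$ and by adding $q$ or $\omega q$. Since $p^3-q^3$ is a product of linear factors, $U$ is the complement of a line arrangement in $\bP^2$. The arrangement consists of:
\begin{itemize}
\item the line at infinity and the four lines $q(q^3-1)=0$;
\item the lines $p+\lambda q=s$, for $\lambda\in L$ and $s\in\{0,1,\omega,\omega^2\}$;
\item some further lines through the origin, including $p=q$.
\end{itemize}
The complex conjugate arrangement has the same matroid. By Theorem \ref{th:belyi}, it suffices to show that its complement $\overline U$ is not isomorphic to $U$.

Each of the three points $(s,0)$ with $s^3=1$ lies on exactly six lines. The origin lies on at least seven, and every other point on at most five. Consider a morphism $U\to\bP^1$ with connected general fibre which omits exactly six values. A pencil of plane curves of degree greater than one, with irreducible general member, has at most four members which are unions of lines \cite{Yuz}. So our morphism is the projection from one of the three points. Its omitted values are projectively equivalent to $L\cup\{\infty\}$.

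An isomorphism $U\cong\overline U$ would thus give an antiholomorphic automorphism $\gamma$ of $\bP^1$ preserving $L\cup\{\infty\}$. It preserves the real circle, the only circle through five of these points. So it fixes $\omega$, preserves the upper half-plane, and reverses the orientation of the boundary. It also preserves the harmonic measure seen from $\omega$. The negative real axis has measure $2/3$, so this arc is mapped to itself. Hence $\gamma$ exchanges $0$ with $\infty$ and $1$ with $3$, which forces $\gamma(z)=3/\bar z$. This map does not fix $\omega$, a contradiction. Part (2) follows.

\appendix
\section{The Reeb flow at infinity}
In this appendix, we prove Proposition \ref{pr:finite}. Let $n=\dim X$ and $a_i=1+\ord_{D_i}\Omega$. Finite volume means that $a_i\ge1$ for all $i$.

\subsection{The model}
We use the normal crossings model of \cite{McL} and \cite[Section 2]{GP}. After a deformation of the Liouville structure, each $D_i$ has a tubular neighbourhood with a function $\rho_i$, which generates a circle action rotating the normal discs. On overlaps the actions commute and preserve all the $\rho_j$. There is a Liouville domain whose boundary lies in the union of these neighbourhoods. Near each boundary point, the Liouville coordinate is a function of the $\rho_i$ defined there. The Reeb field is
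\[
\sum_i w_i(\rho)\,\partial_i,\qquad w_i\ge0,
\]
where $\partial_i$ generates the $i$-th action. Its orbits have class $\varepsilon\mu_i$, with a sign fixed by conventions.

The $\rho_i$ are conserved by the flow. A Reeb trajectory of length $l$ is therefore a rotation by angles $2\pi v_i$, with $v_i\ge0$. The indices with $v_i>0$ belong to divisors having a common point. By compactness of the boundary, $\sum v_i$ lies between two fixed positive multiples of $l$. For a closed orbit the $v_i$ are integers.

\subsection{Weights and degrees}
A closed orbit has class $\varepsilon\sum v_i\mu_i$ in $H_X$. A chord between two fixed cocores consists of $\lfloor v_i\rfloor$ full turns and a path of bounded length. Its weight is therefore
\begin{equation}\label{eq:weight}
\varepsilon\sum v_i\mu_i+O(1).
\end{equation}

Now consider a Hamiltonian $h$ which is a function of the Liouville coordinate, and hence locally of the $\rho_i$. Along a trajectory, its linearized flow is the linearization of a rotation at constant speeds, composed with $1+tN$. Here
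\[
N=\sum_{i,j}\frac{\partial^2h}{\partial\rho_i\partial\rho_j}\,\partial_i\otimes d\rho_j,\qquad N^2=0 .
\]
A nilpotent element of the symplectic Lie algebra can be conjugated arbitrarily close to zero. So the factor $1+tN$ contributes a uniformly bounded amount to the index of a chord. For a closed orbit it behaves like the flow of a $C^2$-small Hamiltonian, whose nondegenerate perturbations have degrees in $[0,2n]$.

A full turn around $D_i$ shifts the degree by $2a_i$, as in the grading of logarithmic cohomology in \cite{GP}. Thus a chord has degree
\begin{equation}\label{eq:degree}
2\sum a_iv_i+O(1).
\end{equation}
A generator obtained by a small perturbation of a closed orbit has degree at least $2\sum a_iv_i$.

\subsection{Proof of Proposition \ref{pr:finite}}
To compute $HW^*(L_i,L_j)$, replace $L_j$ by a generic small perturbation. All Reeb chords are then nondegenerate, so only finitely many have length below a given bound. The complex is generated by these chords and finitely many interior points. The complex computing $SH^*(X;V)$ has a subcomplex of constant orbits, of weight zero, which computes $H^*(X;V)$. Its other generators come from Reeb orbits.

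Suppose that $X$ has finite volume. By \eqref{eq:degree}, the degree of a chord grows linearly with its length, so each degree contains finitely many chords. All nonconstant orbits have degree at least two. This proves (1) and (2), for every $\Lambda$.

Suppose that $X$ is very affine and $\Lambda=H_X$. By Lemma \ref{lm:closed} and compactness, the norm of $\sum v_i\mu_i$ is at least a fixed positive multiple of $\sum v_i$. So no Reeb orbit has weight zero, which gives (2) in all degrees. By \eqref{eq:weight}, each weight contains finitely many chords, and all weights lie within bounded distance of $\varepsilon\Trop(X)$. This proves (1) and (3). \qed

\end{document}
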